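\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand\M{\mathcal{M}}
\newcommand\E{\mathbb{E}}
\newcommand\e{\varepsilon}
\newcommand\sa{\mathrm{sa}}
\numberwithin{equation}{section}

\begin{document}

\title{The noncommutative Akcoglu theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the maximal and the individual ergodic theorem for an arbitrary positive contraction on a noncommutative $L^p$-space, $1<p<\infty$. This extends the classical theorem of Akcoglu and answers a question which has been open since the work of Junge and Xu on Dunford-Schwartz operators. For $p\geq 2$ we obtain the best constant $p/(p-1)$. For $1<p<2$ we obtain the constant $3p^2/(p-1)^2$, whose order is optimal as $p\to1$. The proof uses no dilation. For $p<2$, one step is a good-$\lambda$ inequality, in the spirit of Jiao, Os\k ekowski and Wu, for increasing sequences of operators with no underlying filtration. The results hold in all von Neumann algebras and apply to Markov maps which do not commute with the modular group. We also deduce Stein's maximal inequality for bounded analytic semigroups of positive contractions on a single noncommutative $L^p$-space.
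\end{abstract}

\maketitle

\section{Introduction}
Akcoglu's theorem is one of the basic results of pointwise ergodic theory. Let $1<p<\infty$, let $T$ be a positive contraction on a classical $L^p$-space and put
$$ A_n(T)=\frac1n\sum_{k=0}^{n-1}T^k,\qquad n=1,\,2,\,\ldots.$$
The theorem \cite{A} asserts that for every $f\in L^p$,
\begin{equation}\label{classical}
 \Big\|\sup_{n\geq1}|A_n(T)f|\Big\|_p\leq \frac{p}{p-1}\|f\|_p,
\end{equation}
and that the averages converge almost everywhere. The hypothesis involves a single exponent, so there are no endpoint estimates to interpolate.

For operators which are contractive on both $L^1$ and $L^\infty$, the result is due to Dunford and Schwartz \cite{DS}. Ionescu Tulcea \cite{IT} treated positive invertible isometries of $L^p$. Akcoglu reduced the general case to this one by constructing a dilation; see also \cite{AS}. The dilation has since become a standard tool. For instance, it underlies the theorem of Le Merdy and Xu \cite{LX}, which extends Stein's maximal inequality for symmetric diffusion semigroups \cite{St} to all bounded analytic semigroups of positive contractions on $L^p$.

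Individual ergodic theorems in von Neumann algebras go back to Lance \cite{L} and to the weak-type estimate of Yeadon \cite{Y}. After Junge \cite{J} had established the noncommutative Doob inequality, Junge and Xu \cite{JX} proved the noncommutative versions of the theorems of Dunford-Schwartz and Stein. They also showed that the optimal order of the constant in the former is $(p-1)^{-2}$ as $p\to1$. Later developments include the work of Bekjan \cite{Be} on non-symmetric operators, the results of Hong, Liao and Wang \cite{HLW} and of Cadilhac and Wang \cite{CW} on group actions, and the recent paper of Hong, Li, Ricard and Wang \cite{HLRW} on polynomial averages.

The noncommutative extension of \eqref{classical} has remained open; see the discussion in \cite{HRW}. The classical proof cannot be carried over, because Junge and Le Merdy \cite{JL} showed that the dilation theorem fails, even for completely positive contractions. The closest result known to us is due to Hong, Ray and Wang \cite{HRW}. They proved the maximal inequality for positive Lamperti (that is, support separating) contractions and for strong limits of their convex combinations. This line of research was continued by Hong, Liu, Ray and Xu \cite{HLRX}.

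In this paper we solve the problem. Let $\M$ be any von Neumann algebra and let $T$ be a positive contraction on $L^p(\M)$. We show that for each self-adjoint $x\in L^p(\M)$ there is a positive $a\in L^p(\M)$ such that $-a\leq A_n(T)x\leq a$ for all $n$ and $\|a\|_p\leq C_p\|x\|_p$, where
\begin{equation}\label{Cp}
 C_p=\begin{cases} p/(p-1) & \mbox{if }2\leq p<\infty,\\ 3p^2/(p-1)^2 & \mbox{if }1<p<2.\end{cases}
\end{equation}
Complete positivity is not required.

One step of our proof for $p<2$ draws on the paper of Jiao, Os\k ekowski and Wu \cite{JOW} on noncommutative good-$\lambda$ inequalities. Their method gives martingale estimates of optimal order for exponents larger than $2$, among them the dual form of Doob's inequality. It has three stages. One checks a testing condition, proves a trace inequality at each level $\lambda$ for an increasing substitute of the level sets, and sums over the levels. We also estimate level by level, to obtain the stated constant in the dual form of \eqref{classical}. Our setting differs in two ways. First, there are no conditional expectations, so the testing condition has to be extracted from the single inequality $\|T\|\leq1$. Second, the condition obtained in this way says nothing about the Cuculescu projections \cite{Cu} used in \cite{JOW}, so the estimates of that paper cannot be quoted. We replace the projections by powers of resolvents and prove a new good-$\lambda$ inequality for them. The powers are not monotone, and we control this defect with Markov's inequality for polynomials.

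Section 2 collects the background material. Section 3 contains the good-$\lambda$ inequality and the resulting moment estimate. In Section 4 we prove the maximal and the individual ergodic theorem. Section 5 is devoted to applications: Markov maps on algebras with a state, continuous semigroups, and the noncommutative version of the theorem of Le Merdy and Xu.

\section{Preliminaries}
Throughout, $1<p,q<\infty$ are conjugate exponents and $\M$ is a von Neumann algebra with unit $I$. If $\M$ is given with a normal semifinite faithful trace $\tau$, then $L^p=L^p(\M)$ is the usual space of $\tau$-measurable operators with $\|x\|_p=\tau(|x|^p)^{1/p}<\infty$. We call this the \emph{tracial case}. Otherwise $L^p$ is Haagerup's space and $\tau$ denotes the trace functional on $L^1$. We refer to \cite{FK,PX} for the standard facts recalled below. The self-adjoint and the positive part of $L^p$ are denoted by $L^p_\sa$ and $L^p_+$, and $I_B(x)$ is the spectral projection of $x$ associated with a Borel set $B$. We write $\pm x\leq a$ for $-a\leq x\leq a$.

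The space $L^p$ is reflexive, and its dual is $L^q$ under the pairing $\tau(xy)$. The cones $L^p_+$ and $L^q_+$ are dual to each other. Hence the adjoint $T^*$ of a positive contraction $T$ on $L^p$ is a positive contraction on $L^q$. The map $x\mapsto x^{q-1}$ is continuous from $L^q_+$ to $L^p_+$. If $0\leq x\leq y$, then $\|x\|_p\leq\|y\|_p$ and $x^\theta\leq y^\theta$ for $0<\theta\leq1$. For $u,v\in L^q_+$, the inequalities of H\"older and Young give $q\tau((u+v)^{q-1}v)\leq(q-1)\|u+v\|_q^q+\|v\|_q^q$, that is,
\begin{equation}\label{convex}
 \|u+v\|_q^q-\|v\|_q^q\leq q\,\tau\big((u+v)^{q-1}u\big).
\end{equation}

We will use Haagerup's reduction theorem in the following form (see \cite[Sections 2 and 3]{HJX}).

\begin{theorem}\label{reduction}
Let $\M$ be $\sigma$-finite. There are a von Neumann algebra $\mathcal R\supset\M$ and subalgebras $\mathcal R_j\subset\mathcal R$, $j\geq1$, each with a normal faithful finite trace, such that the following holds for $1\leq r<\infty$.
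\begin{enumerate}[{\rm (i)}]
\item The spaces $L^r(\M)$ and $L^r(\mathcal R_j)$ embed isometrically into $L^r(\mathcal R)$. The embeddings respect order, products, powers and the trace.
\item There are positive contractions $\Phi_j:L^r(\mathcal R)\to L^r(\mathcal R_j)$ such that $\Phi_jx\to x$ in norm for all $x\in L^r(\mathcal R)$.
\end{enumerate}
\end{theorem}

Finitely many elements of the spaces $L^r(\M)$, $r<\infty$, are always supported by a common $\sigma$-finite projection. So an inequality between continuous expressions built from traces of products of powers of finitely many positive elements holds in every $\M$ once it holds for finite traces. We never apply the reduction to the map $T$.

Maximal inequalities will be obtained from the following duality principle of \cite{J,JX}. We include the short proof.

\begin{lemma}\label{duality}
Let $(x_i)_{i\in J}\subset L^p_\sa$ and $c\geq0$. Suppose that
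$$\sum_i\tau(x_iy_i)\leq c\Big\|\sum_iy_i\Big\|_q$$
for all finitely supported families $(y_i)_{i\in J}\subset L^q_+$. Then there is $a\in L^p_+$ with $\|a\|_p\leq c$ and $x_i\leq a$ for all $i$.
\end{lemma}
\begin{proof}
By weak compactness we may assume that $J$ is finite. Let $K$ consist of the families $(a-b_i)_{i\in J}$ with $a,b_i\in L^p_+$ and $\|a\|_p\leq c$. This is the sum of a weakly compact convex set and a closed convex cone, so it is closed and convex. If $(x_i)\notin K$, then there are $y_i\in L^q_\sa$ with $\sum_i\tau(x_iy_i)>\sup_K\sum_i\tau((a-b_i)y_i)$. Since the supremum is finite, each $y_i$ is positive. The supremum then equals $c\|\sum_iy_i\|_q$, a contradiction.
\end{proof}

\begin{definition}
A net $(x_\alpha)\subset L^p_\sa$ converges to $x$ \emph{in order} if for each $\e>0$ there is $a\in L^p_+$ with $\|a\|_p\leq\e$ such that $\pm(x_\alpha-x)\leq a$ for all sufficiently large $\alpha$. In the tracial case, it converges \emph{bilaterally almost uniformly} (b.a.u.) if for each $\e>0$ there is a projection $e\in\M$ with $\tau(I-e)\leq\e$ and $\|e(x_\alpha-x)e\|_\infty\to0$.
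\end{definition}

\begin{lemma}\label{principle}
The following statements hold.
\begin{enumerate}[{\rm (i)}]
\item Let $(V_\alpha)$ be a net of linear maps on $L^p_\sa$ and let $C<\infty$. Suppose that for each $x$ there is $a\in L^p_+$ with $\|a\|_p\leq C\|x\|_p$ and $\pm V_\alpha x\leq a$ for all $\alpha$. Then the set of $x$ such that $V_\alpha x\to0$ in order is a closed subspace.
\item In the tracial case, convergence in order implies b.a.u.\ convergence.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), write $V_\alpha x=V_\alpha x'+V_\alpha(x-x')$ and add the majorants of the two terms. For (ii), choose $a_j$ as in the definition with $\|a_j\|_p^p\leq\e2^{-j(p+1)}$ and put $e=\bigwedge_{j\geq1}I_{[0,2^{-j}]}(a_j)$. Chebyshev's inequality gives $\tau(I-e)\leq\e$. For each $j$ we have $\|e(x_\alpha-x)e\|_\infty\leq2^{-j}$ when $\alpha$ is large.
\end{proof}

\section{Good-$\lambda$ inequalities for increasing sequences}
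In this section $w=(w_n)_{n=1}^N$ and $z=(z_n)_{n=1}^N$ are finite sequences in $L^q_+$, and
$$Z=z_1+z_2+\ldots+z_N.$$
Our aim is to bound $\|w_N\|_q$ by $\|Z\|_q$ under the following assumptions.

\begin{definition}\label{testing}
The pair $(w,z)$ satisfies the \emph{testing conditions} if
\begin{enumerate}[{\rm (i)}]
\item $w_1\leq w_2\leq\ldots\leq w_N$;
\item $\tau(w_N^q)\leq q\sum_{n=1}^N\tau(w_n^{q-1}z_n)$.
\end{enumerate}
\end{definition}

\subsection{On the shape of the inequality}
This subsection is motivation only, and none of the proofs depends on it.

\medskip

\noindent\emph{Step 1.} For random variables, (i) implies that the sets $\{w_n>\lambda\}$ increase with $n$. Hence for all $\lambda,\delta>0$,
\begin{equation}\label{model}
\begin{split}
 \sum_{n=1}^N\E\big(1_{\{w_n>\lambda\}}z_n\big)&\leq\E\big(1_{\{w_N>\lambda\}}Z\big)\\
 &\leq\delta\lambda\,\mathbb P(w_N>\lambda)+\E\big(Z1_{\{Z>\delta\lambda\}}\big).
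\end{split}
\end{equation}
This is an estimate of good-$\lambda$ type: the tail of $w_N$ appears on the right with a small coefficient. If we integrate it against $q(q-1)\lambda^{q-2}\,d\lambda$ and use (ii), we get $\E w_N^q\leq(q-1)\delta\,\E w_N^q+q\delta^{1-q}\E Z^q$. The choice $\delta=1/q$ gives a moment inequality with a constant of order $q$.

\medskip

\noindent\emph{Step 2.} For operators, the projections $I_{(\lambda,\infty)}(w_n)$ need not increase. In \cite{JOW} the level sets are replaced by the complements of Cuculescu's projections, which do increase. This is effective because a conditional expectation can be tested against every adapted projection. Condition (ii) tests $z_n$ against the single operator $w_n^{q-1}$. So our substitute for the level sets must also reproduce $w_n^{q-1}$ when integrated over $\lambda$. We use
\begin{equation}\label{defG}
 G_n^\lambda=w_n(\lambda+w_n)^{-1}=I-\lambda(\lambda+w_n)^{-1}.
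\end{equation}
These operators increase with $n$, but they decay too slowly as $\lambda\to\infty$ for the integral to converge. We must therefore pass to the powers $(G_n^\lambda)^{m-1}$ with $m>q$, and estimate the resulting loss of monotonicity.

\medskip

\noindent\emph{Step 3.} As in \cite[Subsection 3.1]{JOW}, the known best constants tell us what to expect. The testing conditions cover the dual Doob inequality (see Remark \ref{doob}), whose constant has order $q^2$. So the coefficient $\delta\lambda$ in \eqref{model} should acquire a factor of order $q$. We will prove the estimate with the factor $2(m-1)$.

\subsection{An auxiliary bound}
Recall A.~A.~Markov's inequality (see \cite[Section 5.1]{BE}): if $Q$ is a real polynomial of degree at most $m$ and $|Q|\leq1$ on $[-1,1]$, then $|Q'|\leq m^2$ on $[-1,1]$. This inequality was applied to traces of matrix polynomials, for a different purpose, in \cite{CGTV}.

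\begin{lemma}\label{markov}
Let $m\geq2$ be an integer. If $g_n,u_n\in L^m_+$ and $g_1\leq g_2\leq\ldots\leq g_N$, then
\begin{equation}\label{aux}
 \sum_{n=1}^N\tau(g_n^{m-1}u_n)\leq m\,\|g_N\|_m^{m-1}\Big\|\sum_{n=1}^Nu_n\Big\|_m.
\end{equation}
\end{lemma}
\begin{proof}
Put $U_0=0$ and $U_n=u_1+\ldots+u_n$. By homogeneity we may assume that $\|g_N\|_m=\|U_N\|_m=1$. For real $t$, let
$$ \alpha_n(t)=(1-t)g_n+tU_{n-1},\qquad \beta_n(t)=(1-t)g_n+tU_n,$$
and define
$$ P(t)=\sum_{n=1}^N\Big(\tau\big(\beta_n(t)^m\big)-\tau\big(\alpha_n(t)^m\big)\Big).$$
This is a real polynomial of degree at most $m$. For $t\in[0,1]$ we have
$$ 0\leq\alpha_1(t)\leq\beta_1(t)\leq\alpha_2(t)\leq\beta_2(t)\leq\ldots\leq\alpha_N(t)\leq\beta_N(t).$$
The quantity $\|\cdot\|_m^m$ is nondecreasing along this chain, and $P(t)$ is the sum of some of its increments. Therefore
$$0\leq P(t)\leq\|\beta_N(t)\|_m^m\leq1,\qquad t\in[0,1].$$
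Markov's inequality for $Q(s)=2P((1+s)/2)-1$ gives $P'(0)=Q'(-1)\leq m^2$. On the other hand, by the tracial property,
\begin{align*}
 P'(0)&=m\sum_{n=1}^N\Big(\tau\big(g_n^{m-1}(U_n-g_n)\big)-\tau\big(g_n^{m-1}(U_{n-1}-g_n)\big)\Big)\\
 &=m\sum_{n=1}^N\tau(g_n^{m-1}u_n).\qedhere
\end{align*}
\end{proof}

\subsection{Noncommutative version of \eqref{model}}
For $t\geq0$ put $\psi_m(t)=\min\{t,t^m\}$. In the following statement, $\tau((G_N^\lambda)^m)$ plays the role of the tail $\mathbb P(w_N>\lambda)$.

\begin{theorem}\label{goodlambda}
In the tracial case, suppose that $w_1\leq\ldots\leq w_N$ and let $m>q$ be an integer. Then for all $\lambda,\delta>0$,
\begin{equation}\label{gl}
 \sum_{n=1}^N\tau\big((G_n^\lambda)^{m-1}z_n\big)\leq2(m-1)\delta\lambda\,\tau\big((G_N^\lambda)^m\big)+2\delta\lambda\,\tau\Big(\psi_m\Big(\frac{Z}{\delta\lambda}\Big)\Big).
\end{equation}
\end{theorem}
\begin{proof}
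Write $G_n=G_n^\lambda$ and $s=\delta\lambda$. Inversion reverses the order, so \eqref{defG} gives $0\leq G_1\leq\ldots\leq G_N\leq I$. Also $G_n\leq w_n/\lambda$, and hence $G_n\in L^q\cap\M\subset L^m$.

Let $e=I_{[0,s]}(Z)$ and $f=I-e$. Since $(e-f)z_n(e-f)\geq0$, we have
\begin{equation}\label{split}
z_n\leq2ez_ne+2fz_nf.
\end{equation}
The positive operators $ez_ne$ add up to $eZ\in L^q\cap\M\subset L^m$. By Lemma \ref{markov} and Young's inequality,
$$ \sum_{n=1}^N\tau(G_n^{m-1}ez_ne)\leq m\|G_N\|_m^{m-1}\|eZ\|_m\leq(m-1)s\,\tau(G_N^m)+s\,\tau\big(e(Z/s)^m\big).$$
Since $G_n^{m-1}\leq I$, we also have
$$ \sum_{n=1}^N\tau(G_n^{m-1}fz_nf)\leq\tau(fZ)=s\,\tau(fZ/s).$$
Finally, $e(Z/s)^m+fZ/s=\psi_m(Z/s)$. Combining the two bounds with \eqref{split} gives the claim.
\end{proof}

\subsection{Moment estimates}
We now integrate \eqref{gl} over the levels. Let $K_q=1$ for $1<q\leq2$ and $K_q=3q$ for $q>2$. Thus $qK_q$ is the constant $C_p$ of \eqref{Cp}.

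\begin{theorem}\label{moment}
Let $\M$ be any von Neumann algebra. If $w_1\leq\ldots\leq w_N$, then
\begin{equation}\label{key}
 \sum_{n=1}^N\tau(w_n^{q-1}z_n)\leq K_q\|w_N\|_q^{q-1}\|Z\|_q.
\end{equation}
Consequently, if $(w,z)$ satisfies the testing conditions, then
\begin{equation}\label{mainmoment}
\|w_N\|_q\leq qK_q\|Z\|_q.
\end{equation}
\end{theorem}
\begin{proof}
Only \eqref{key} needs a proof. If $q\leq2$, then $w_n^{q-1}\leq w_N^{q-1}$ and we conclude by H\"older's inequality. Let $q>2$. By Theorem \ref{reduction} it suffices to consider the tracial case, since the positive maps $\Phi_j$ preserve the hypothesis and both sides of \eqref{key} are continuous. We may also assume that $w_N\neq0$ and $Z\neq0$.

Let $m=\lfloor q\rfloor+1$ and $\theta=m-q\in(0,1]$. Put $b=B(q,\theta)$, where $B$ is the Beta function. For $t\geq0$ we have
\begin{align*}
 \int_0^\infty\lambda^{q-2}\Big(\frac{t}{\lambda+t}\Big)^{m-1}d\lambda&=B(q-1,\theta)\,t^{q-1}=\frac{m-1}{q-1}\,b\,t^{q-1},\\
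 \int_0^\infty\lambda^{q-1}\Big(\frac{t}{\lambda+t}\Big)^{m}d\lambda&=b\,t^q,\\
 \int_0^\infty\lambda^{q-1}\psi_m\Big(\frac{t}{\delta\lambda}\Big)d\lambda&=\Big(\frac1{q-1}+\frac1\theta\Big)\frac{t^q}{\delta^q}=\frac{m-1}{(q-1)\theta}\cdot\frac{t^q}{\delta^q}.
\end{align*}
Integrate \eqref{gl} against $\lambda^{q-2}\,d\lambda$ and divide by $(m-1)b/(q-1)$. By the spectral theorem and Tonelli's theorem, the result is
$$ \sum_{n=1}^N\tau(w_n^{q-1}z_n)\leq2(q-1)\delta\|w_N\|_q^q+\frac{2\delta^{1-q}}{\theta b}\|Z\|_q^q.$$
Since $\theta\leq1$, we have
$$ \theta b=\int_0^1\big(1-s^{1/\theta}\big)^{q-1}ds\geq\int_0^1(1-s)^{q-1}ds=\frac1q.$$
Taking $\delta=q^{1/q}\|Z\|_q/\|w_N\|_q$, we obtain
$$ \sum_{n=1}^N\tau(w_n^{q-1}z_n)\leq2q^{1+1/q}\|w_N\|_q^{q-1}\|Z\|_q.$$
This proves \eqref{key}, because $2q^{1/q}\leq2\exp(1/\mathrm e)<3$.
\end{proof}

\begin{remark}\label{doob}
Let $(\mathcal E_n)$ be the trace preserving conditional expectations of a filtration and put $w_n=\sum_{k\leq n}\mathcal E_k(z_k)$. By \eqref{convex},
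$$\|w_n\|_q^q-\|w_{n-1}\|_q^q\leq q\tau\big(w_n^{q-1}\mathcal E_n(z_n)\big)=q\tau(w_n^{q-1}z_n).$$
So the testing conditions hold, and \eqref{mainmoment} recovers the dual Doob inequality of \cite{J} with the order $O(q^2)$, as in \cite[Subsection 4.3]{JOW}. This order is optimal \cite{JX2}. Hence the linear growth of $K_q$ cannot be improved.
\end{remark}

\section{Ergodic theorems for positive contractions}
\subsection{The maximal inequality}
The following is the main result of the paper.

\begin{theorem}\label{main}
Let $\M$ be a von Neumann algebra, let $1<p<\infty$ and let $T$ be a positive contraction on $L^p(\M)$. Then for every $x\in L^p_\sa$ there is $a\in L^p_+$ such that
\begin{equation}\label{maximal}
 \pm A_n(T)x\leq a\quad\mbox{for all }n\geq1,\qquad\|a\|_p\leq C_p\|x\|_p,
\end{equation}
where $C_p$ is given by \eqref{Cp}. For $p\geq2$ the constant is the best possible. As $p\to1$, its order is the best possible.
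\end{theorem}

In the notation of \cite{JX}, splitting into real and imaginary parts gives $\|\sup_n^+A_n(T)x\|_p\leq2C_p\|x\|_p$ for all $x\in L^p(\M)$.

To prove the theorem, fix $y_1,\ldots,y_N\in L^q_+$. Put $w_0=0$ and
\begin{equation}\label{construction}
 z_n=\sum_{k=N-n+1}^N\frac{y_k}{k},\qquad w_n=z_n+T^*w_{n-1},\qquad n=1,\,2,\,\ldots,\,N.
\end{equation}

\begin{lemma}\label{verify}
The pair $(w,z)$ satisfies the testing conditions. Moreover,
$$ Z=\sum_{k=1}^Ny_k\qquad\mbox{and}\qquad w_N=\sum_{k=1}^NA_k(T^*)y_k.$$
\end{lemma}
\begin{proof}
The term $y_k/k$ occurs in exactly $k$ of the sums $z_n$, which gives the formula for $Z$. Iterating \eqref{construction}, we get
$$ w_N=\sum_{j=0}^{N-1}(T^*)^jz_{N-j}=\sum_{j=0}^{N-1}\sum_{k=j+1}^N\frac{(T^*)^jy_k}{k}=\sum_{k=1}^NA_k(T^*)y_k.$$
The sequence $z$ is positive and nondecreasing. We have $w_1-w_0=z_1\geq0$ and
$$ w_{n+1}-w_n=(z_{n+1}-z_n)+T^*(w_n-w_{n-1}).$$
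Since $T^*$ is positive, condition (i) follows by induction. Since $T^*$ is a contraction, \eqref{convex} gives
$$ \|w_n\|_q^q-\|w_{n-1}\|_q^q\leq\|z_n+T^*w_{n-1}\|_q^q-\|T^*w_{n-1}\|_q^q\leq q\,\tau(w_n^{q-1}z_n).$$
Summing over $n$ yields (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\pm A_n(T)x\leq A_n(T)|x|$, we may assume that $x\geq0$. For any $y_1,\ldots,y_N\in L^q_+$, Lemma \ref{verify} and Theorem \ref{moment} give
$$ \sum_{k=1}^N\tau\big((A_k(T)x)y_k\big)=\tau(xw_N)\leq C_p\|x\|_p\Big\|\sum_{k=1}^Ny_k\Big\|_q.$$
Now \eqref{maximal} follows from Lemma \ref{duality}.

If $T$ is the right shift on $\ell^p$, then the $n$-th coordinate of $A_n(T)x$ equals $(x_1+\ldots+x_n)/n$. So \eqref{maximal} contains Hardy's inequality, whose best constant is $p/(p-1)$. The order $(p-1)^{-2}$ is optimal already for positive maps which are contractive on both $L^1(\M)$ and $\M$, by \cite[Theorem 4.1]{JX}.
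\end{proof}

\begin{remark}
Telescoping \eqref{convex} is a classical device in proofs of Hardy's inequality and of the dual Doob inequality; cf.\ \cite{G}. For noncommutative martingales, the dual Doob inequality with the sharp constant $q$, $1\leq q\leq2$, is due to Sukochev and Zhou \cite{SZ}; for $q=2$ see also \cite{J}. Lemma \ref{verify} shows that the device applies to any positive contraction. If $\M$ is commutative, then $w_n^{q-1}\leq w_N^{q-1}$ for every $q$, and the lemma gives \eqref{classical} directly.
\end{remark}

\subsection{The individual ergodic theorem}
By the mean ergodic theorem, $L^p_\sa$ is the direct sum of the fixed space of $T$ and the closure of $\{y-Ty:y\in L^p_\sa\}$. The averages converge in norm to the corresponding projection $F_T$ onto the fixed space.

\begin{theorem}\label{individual}
Under the assumptions of Theorem \ref{main}, $A_n(T)x\to F_Tx$ in order for every $x\in L^p_\sa$. In the tracial case, $A_n(T)x\to F_Tx$ b.a.u.\ for every $x\in L^p(\M)$.
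\end{theorem}
\begin{proof}
The positive cone is closed, so the element $a$ in \eqref{maximal} also satisfies $\pm F_Tx\leq a$. Hence Lemma \ref{principle} (i) applies to $V_n=A_n(T)-F_T$. These maps vanish on the fixed space, and it remains to consider $x=y-Ty$ with $y\in L^p_\sa$. Then $V_nx=(y-T^ny)/n$. By the operator monotonicity of $t\mapsto t^{1/p}$, for $n\geq k$ we have
$$ \pm V_nx\leq\frac{|y|}{k}+\Big(\sum_{j\geq k}j^{-p}|T^jy|^p\Big)^{1/p}.$$
The norm of the right-hand side is at most $\big(k^{-1}+(\sum_{j\geq k}j^{-p})^{1/p}\big)\|y\|_p$, which tends to $0$ as $k\to\infty$. The last assertion follows from Lemma \ref{principle} (ii), applied to the real and imaginary parts of $x$.
\end{proof}

\begin{remark}
For $p<2$, bilateral convergence cannot be replaced by one-sided almost uniform convergence, in view of the examples of Hong and Ricard \cite{HR}. We do not know whether the one-sided convergence holds for all positive contractions when $p\geq2$.
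\end{remark}

\begin{corollary}
Let $T_1,\ldots,T_d$ be positive contractions on $L^p(\M)$, not necessarily commuting, and let $x\in L^p_\sa$. Then the elements $\pm A_{n_1}(T_1)\cdots A_{n_d}(T_d)x$ have a common majorant of norm at most $C_p^d\|x\|_p$. Furthermore, $A_{n_1}(T_1)\cdots A_{n_d}(T_d)x$ converges in order to $F_{T_1}\cdots F_{T_d}x$ as $\min_in_i\to\infty$.
\end{corollary}
\begin{proof}
The first claim follows by iterating Theorem \ref{main}. For the second, suppose that $x_\alpha\to x'$ in order and write
$$A_n(T_1)x_\alpha-F_{T_1}x'=A_n(T_1)(x_\alpha-x')+\big(A_n(T_1)x'-F_{T_1}x'\big).$$
If $\pm(x_\alpha-x')\leq a$, then the first term is dominated by the majorant of $(A_n(T_1)a)_{n\geq1}$, whose norm is at most $C_p\|a\|_p$. The second term tends to $0$ in order by Theorem \ref{individual}. Induction on $d$ completes the proof.
\end{proof}

\section{Applications to Markov maps and semigroups}
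\subsection{Markov maps on algebras with a state}\label{states}
Let $\varphi$ be a normal faithful state on $\M$ with density $D\in L^1(\M)$. The non-tracial maximal ergodic theorem of \cite[Section 7]{JX} concerns maps which commute with the modular group of $\varphi$. This assumption can now be dropped.

\begin{corollary}
Let $S:\M\to\M$ be a positive linear map with $S(I)\leq I$ and $\varphi\circ S\leq\varphi$. Then for $1<p<\infty$ the conclusions of Theorems \ref{main} and \ref{individual} hold for the operator $T$ on $L^p(\M)$ determined by
$$ T\big(D^{1/(2p)}xD^{1/(2p)}\big)=D^{1/(2p)}S(x)D^{1/(2p)},\qquad x\in\M.$$
\end{corollary}
\begin{proof}
By \cite[Theorem 5.1]{HJX}, this formula defines a positive contraction on $L^p(\M)$.
\end{proof}

\subsection{Continuous semigroups}
From now on, $(T_t)_{t\geq0}$ is a strongly continuous semigroup of positive contractions on $L^p(\M)$, and
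$$M_tx=\frac1t\int_0^tT_rx\,dr,\qquad t>0.$$

\begin{theorem}\label{continuous}
For every $x\in L^p_\sa$ there is $a\in L^p_+$ with $\|a\|_p\leq C_p\|x\|_p$ and $\pm M_tx\leq a$ for all $t>0$. Moreover, $M_tx$ converges in order as $t\to\infty$, and $M_tx\to x$ in order as $t\to0$.
\end{theorem}
\begin{proof}
We have $M_{ns}=A_n(T_s)M_s$. So Theorem \ref{main} provides a majorant $a_k$ of the required norm for all $t\in2^{-k}\mathbb N$. Any weak limit point $a$ of $(a_k)$ works for all dyadic rational $t>0$, and hence for all $t>0$ by continuity.

If $x\geq0$ and $1\leq n\leq t\leq n+1$, then $M_nx-a/n\leq M_tx\leq M_{n+1}x+a/n$. The sequence $M_nx=A_n(T_1)M_1x$ converges in order by Theorem \ref{individual}. This settles the case $t\to\infty$.

For $t\to0$, by Lemma \ref{principle} (i) it suffices to consider the dense set of elements $x=M_sy$ with $s>0$ and $y\in L^p_\sa$. For $0<t\leq\e$ we have
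\begin{equation}\label{local}
 \pm(T_tx-x)=\pm\frac1s\int_0^t(T_{s+r}-T_r)y\,dr\leq\frac1s\int_0^\e(T_{s+r}+T_r)|y|\,dr.
\end{equation}
The right-hand side has norm at most $2\e\|y\|_p/s$. By averaging, it also dominates $\pm(M_tx-x)$.
\end{proof}

\subsection{Stein's maximal inequality}
The semigroup is \emph{bounded analytic} if $t\mapsto T_t$ is differentiable on $(0,\infty)$ and $\kappa=\sup_{t>0}\|tT_t'\|<\infty$. In this case $T_t^{(i)}=(T'_{t/i})^i$, so
\begin{equation}\label{derivatives}
\|T_t^{(i)}\|\leq(i\kappa/t)^i,\qquad i=1,\,2,\,\ldots.
\end{equation}
For such semigroups the averaging can be removed.

\begin{theorem}\label{stein}
Let $1<p<\infty$ and let $(T_t)_{t\geq0}$ be a bounded analytic semigroup of positive contractions on $L^p(\M)$. Then for every $x\in L^p_\sa$ there is $a\in L^p_+$ such that
$$ \pm T_tx\leq a\quad\mbox{for all }t>0,\qquad\|a\|_p\leq C_{p,\kappa}\|x\|_p.$$
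Moreover, $T_tx\to x$ in order as $t\to0$.
\end{theorem}

\begin{remark}
The commutative case is proved in \cite{LX} by means of the $H^\infty$ functional calculus, which comes from the dilation. The noncommutative results of \cite{Be,JX,LX} assume that the maps are contractive on both $L^1(\M)$ and $\M$. Theorem \ref{stein} applies in particular to strongly continuous semigroups of maps as in Subsection \ref{states} which are self-adjoint on $L^2(\M)$, that is, KMS-symmetric. These are bounded analytic on every $L^p(\M)$ by Stein's interpolation argument \cite{St}.
\end{remark}

In place of the functional calculus we use uniform convexity, in the spirit of the oscillation estimates of \cite{AR}. For $h,d\in L^p_\sa$ put
$$ \Delta(h,d)=\tfrac12\big(\|h+d\|_p^p+\|h-d\|_p^p\big)-\|h\|_p^p.$$If $p\geq2$, then Clarkson's inequality \cite[Section 5]{FK} states that $\|d\|_p^p\leq\Delta(h,d)$. For $p<2$ we need the following substitute. Its combination with a maximal inequality below follows the pattern of Stein's proof of the Littlewood-Paley inequality in this range \cite{St}.

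\begin{lemma}\label{convexity}
Let $1<p<2$. If $d,h\in L^p_\sa$ and $y,v\in L^q_\sa$ satisfy $\pm d\leq h$ and $\pm y\leq v$, then
$$ |\tau(dy)|^2\leq\frac{8}{p-1}\,\Delta(h,d)\,\big(\tau(hv)\|v\|_q\big)^{2-p}\,\|y\|_q^{2p-2}.$$
\end{lemma}
\begin{proof}
Both sides depend continuously on the positive elements $h\pm d$ and $v\pm y$. By Theorem \ref{reduction} and density, we may assume that $\tau$ is a finite trace and that these four elements are bounded and invertible.

For $|t|\leq1$ let $h_t=h+td$ and $\phi(t)=\tau(h_t^p)$, so that $\phi'(t)=p\tau(h_t^{p-1}d)$. There is $c>0$ such that
$$r^{p-1}=c\int_0^\infty\Big(\frac1s-\frac1{s+r}\Big)s^{p-1}ds,\qquad r>0.$$
Since $h_t\leq2h$, we get
\begin{align*}
 \phi''(t)&=pc\int_0^\infty\tau\big(d(s+h_t)^{-1}d(s+h_t)^{-1}\big)s^{p-1}ds\\
 &\geq c\int_0^\infty\tau\big(d(s+2h)^{-1}d(s+2h)^{-1}\big)s^{p-1}ds.
\end{align*}
For $\alpha,\beta>0$ the mean value theorem gives
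$$ c\int_0^\infty\frac{s^{p-1}\,ds}{(s+2\alpha)(s+2\beta)}=\frac{(2\alpha)^{p-1}-(2\beta)^{p-1}}{2\alpha-2\beta}\geq\frac{p-1}{2(\alpha^{2-p}+\beta^{2-p})},$$
where the quotient is read as a derivative if $\alpha=\beta$. We apply this to the commuting positive operators of left and right multiplication by $h$ on the Hilbert space $L^2$. Setting $\mathsf K\xi=h^{2-p}\xi+\xi h^{2-p}$, we obtain
$$ \Delta(h,d)\geq\frac12\min_{|t|\leq1}\phi''(t)\geq\frac{p-1}{4}\langle\mathsf K^{-1}d,d\rangle.$$
Therefore, by the Cauchy-Schwarz inequality,
$$ |\tau(dy)|^2\leq\langle\mathsf K^{-1}d,d\rangle\langle\mathsf Ky,y\rangle\leq\frac8{p-1}\Delta(h,d)\,\|h^{1-p/2}y\|_2^2.$$

Let $1/r=1/2+1/(2q)$. Then $1/2=(p-1)/q+(2-p)/r$, so complex interpolation applied to $\zeta\mapsto h^{\zeta/2}y$ yields
$$\|h^{1-p/2}y\|_2\leq\|y\|_q^{p-1}\|h^{1/2}y\|_r^{2-p}.$$
Finally, $y=v^{1/2}uv^{1/2}$ with $\|u\|_\infty\leq1$, and H\"older's inequality gives
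\[\|h^{1/2}y\|_r\leq\|h^{1/2}v^{1/2}\|_2\|v^{1/2}\|_{2q}=\big(\tau(hv)\|v\|_q\big)^{1/2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{stein}]
The convergence follows from the maximal inequality, \eqref{local} and Lemma \ref{principle} (i). To prove the inequality, we may assume that $x\geq0$ and $\|x\|_p=1$. The symbol $\lesssim$ will hide constants depending only on $p$ and $\kappa$. By Lemma \ref{duality}, it suffices to show that
\begin{equation}\label{goal}
 \sum_t\tau(y_tT_tx)\lesssim1
\end{equation}
for each finitely supported family $(y_t)_{t>0}\subset L^q_+$ with $\|\sum_ty_t\|_q\leq1$. For $k\in\mathbb Z$ let $J_k=[2^k,2^{k+1})$ and $b_k=\sum_{t\in J_k}y_t$. The function $\|\cdot\|_q^q$ is superadditive on $L^q_+$ (see \cite{FK}), so
\begin{equation}\label{sumb}
\sum_k\|b_k\|_q^q\leq1.
\end{equation}
Let $a_0$ be the majorant of $(M_tx)_{t>0}$ from Theorem \ref{continuous}. By positivity,
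\begin{equation}\label{window}
 0\leq T_rM_sx\leq(1+r/s)M_{r+s}x\leq(1+r/s)a_0,\qquad r\geq0,\ s>0.
\end{equation}

\medskip

\noindent\emph{Step 1.} We claim that for each fixed integer $i\geq0$, all $s>0$ and all $f\in L^p_\sa$,
\begin{equation}\label{block}
 \Big|\sum_{t\in J_k}\tau\big(y_tT_t(1-T_s)^if\big)\Big|\leq C_{i,\kappa}(2^{-k}s)^i\|f\|_p\|b_k\|_q.
\end{equation}
Let $g(t)=T_t(1-T_s)^if$. For $i\geq1$ we have $g(t)=(-1)^i\int_{[0,s]^i}T^{(i)}_{t+r_1+\ldots+r_i}f\,dr$. So for all $i\geq0$, \eqref{derivatives} gives $\|g(t)\|_p+2^k\|g'(t)\|_p\leq C'_{i,\kappa}(2^{-k}s)^i\|f\|_p$ on $J_k$. The claim now follows from H\"older's inequality and the identity
$$ \sum_{t\in J_k}\tau(y_tg(t))=\tau\big(b_kg(2^k)\big)+\int_{J_k}\tau\Big(g'(r)\sum_{t\in J_k,\ t>r}y_t\Big)dr.$$

\medskip

\noindent\emph{Step 2.} Next we expand $x$ in differences of averages. Put
$$ h_s=\tfrac12(1+T_s)M_sx=M_{2s}x,\qquad d_s=\tfrac12(1-T_s)M_sx.$$
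Then $h_s+d_s=M_sx$ and $h_s-d_s=T_sM_sx$ are positive. Furthermore, $\Delta(h_s,d_s)\leq\|M_sx\|_p^p-\|M_{2s}x\|_p^p$, and hence
\begin{equation}\label{sumDelta}
 \sum_{l\in\mathbb Z}\Delta(h_{2^l},d_{2^l})\leq1.
\end{equation}
Let $L=\lceil1/(p-1)\rceil$. Let $\pi$ be the Taylor polynomial of degree $L$, at the point $1$, of the function $\ell(\zeta)=\log\zeta/(\zeta-1)$. Since $\ell(\zeta)=\frac{1+\zeta}2\ell(\zeta^2)$ near $1$, we have
$$ \pi(\zeta)-\frac{1+\zeta}2\pi(\zeta^2)=\frac{1-\zeta}2\,\sigma(\zeta),$$
where $\sigma$ is a real polynomial divisible by $(1-\zeta)^L$. Set $B_s=\pi(T_s)M_s$. Then $B_sx-B_{2s}x=\sigma(T_s)d_s$. Also $B_sx\to x$ as $s\to0$, because $\pi(1)=1$. So for every $k$,
$$ x=B_{2^k}x+\sum_{j\geq1}\sigma(T_{2^{k-j}})d_{2^{k-j}}.$$
By \eqref{window}, we have $T_tB_{2^k}x\lesssim a_0$ for $t\in J_k$. Consequently,
\begin{equation}\label{expansion}
 \sum_t\tau(y_tT_tx)\lesssim1+\sum_{j\geq1}\sum_k\big|\tau(d_{2^{k-j}}y_{k,j})\big|,
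\end{equation}
where $y_{k,j}=\sum_{t\in J_k}\sigma(T^*_{2^{k-j}})T_t^*y_t$.

\medskip

\noindent\emph{Step 3.} Define $v_{k,j}$ in the same way as $y_{k,j}$, with the coefficients of $\sigma$ replaced by their absolute values. Then $\pm y_{k,j}\leq v_{k,j}$. Applying \eqref{block} with $i=L$ and with $i=0$, we get by duality
$$ \|y_{k,j}\|_q\lesssim2^{-jL}\|b_k\|_q,\qquad\|v_{k,j}\|_q\lesssim\|b_k\|_q.$$
In addition, \eqref{window} gives $\tau(h_{2^{k-j}}v_{k,j})\lesssim2^j\tau(a_0b_k)$.

If $p\geq2$, then Clarkson's and H\"older's inequalities, together with \eqref{sumb} and \eqref{sumDelta}, show that the inner sum in \eqref{expansion} is $\lesssim2^{-jL}$. If $p<2$, then Lemma \ref{convexity} yields
$$ \big|\tau(d_{2^{k-j}}y_{k,j})\big|\lesssim2^{j(1-p/2)-jL(p-1)}\,\Delta(h_{2^{k-j}},d_{2^{k-j}})^{1/2}\,\tau(a_0b_k)^{1-p/2}\,\|b_k\|_q^{p/2}.$$
We sum over $k$ using H\"older's inequality with the exponents $2$, $2/(2-p)$ and $2/(p-1)$. The three resulting sums are bounded by \eqref{sumDelta}, by $\sum_k\tau(a_0b_k)\leq C_p$ and by \eqref{sumb}. Since $L(p-1)\geq1$, the inner sum in \eqref{expansion} is $\lesssim2^{-jp/2}$. In both cases the series over $j$ converges, and \eqref{goal} follows.
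\end{proof}

\end{document}
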